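\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
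\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\fn}{\mathfrak{n}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\gr}{gr}
\newcommand{\RG}{\mathrm{R}\Gamma}

\begin{document}

\title[Universality of the moduli space of vector bundles]{Universality of the derived category of the moduli space of vector bundles and its applications}
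\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the moduli space of stable rank $r$ vector bundles with a fixed determinant of coprime degree on a curve of genus at least two. We prove that every category over $\QQ$ with a full exceptional collection, tensored with the derived category of a power of the Jacobian, is a semiorthogonal component of its derived category as soon as $r$ exceeds a bound independent of the curve. Consequently, in large rank the moduli space carries a phantom, and its semiorthogonal decompositions do not have the Jordan-H\"older property. We also embed the derived categories of the coprime moduli spaces of rank $s$ whenever $r \ge s^{2}+2$. The main construction transports sheaves on an unstable stratum of a moduli stack of smaller rank to the moduli space of stable bundles.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

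Moduli spaces of vector bundles on a curve are among the best understood Fano varieties of high dimension. Their cohomology and their motives are built from those of the curve, and one expects a similar description of their derived categories. This paper asks which categories occur as semiorthogonal components. We show that in large rank there are far more of them than the motive suggests.

Fix a connected smooth projective curve $X$ of genus $g \ge 2$, an integer $r \ge 2$, and a line bundle $L$ whose degree is prime to $r$. We write $\rM(r, L)$ for the moduli space of stable bundles of rank $r$ and determinant $L$, a smooth Fano variety of Picard number one. Let $X_{k}$ be the $k$-th symmetric product of $X$ and let $\Jac(X)$ be the Jacobian.

Our main result says that, up to a Jacobian factor, $\rD^{b}(\rM(r, L))$ eventually contains any given exceptional collection defined over $\QQ$.

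\begin{theoremletter}\label{thm:universality}
Let $\cT$ be a proper dg category over $\QQ$ with a full exceptional collection. There is a positive integer $N$, depending only on $\cT$, with the following property. For every curve $X$ of genus $g \ge 2$, every $r > 112N^{4}$, and every $L$ of degree prime to $r$, there is an admissible embedding
\[
	\cT_{\CC} \otimes \rD^{b}(\Jac(X)^{2N}) \hookrightarrow \rD^{b}(\rM(r, L)).
\]
\end{theoremletter}

For instance, $\cT$ may be the derived category of a smooth projective toric variety, of a blow-up of $\PP^{2}$ at rational points, or of an acyclic quiver with arbitrary relations over $\QQ$. We give two applications, one of the theorem and one of its proof.

\subsection{Phantoms on $\rM(r, L)$}

The Poincar\'e bundle embeds $\rD^{b}(X)$ into $\rD^{b}(\rM(r, L))$. This was proved in increasing generality by Narasimhan, Fonarev-Kuznetsov, Belmans-Mukhopadhyay, and Lee-Moon (\cite{Nar17, FK18, BM19, LM21}). For $r = 2$, Tevelev-Torres and Xu-Yau found the components $\rD^{b}(X_{k})$ predicted by Narasimhan and Belmans-Galkin-Mukhopadhyay (\cite{TT24, XY21}). Their complement could still have been a \emph{phantom}, that is, a nonzero admissible subcategory with trivial Grothendieck group and Hochschild homology. Tevelev proved that it is zero (\cite{Tev23}). In higher rank, the expectation is as follows.

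\begin{conjecture}[\protect{\cite[Conjecture 1.3]{GL20}}]\label{conj:GL}
The category $\rD^{b}(\rM(r, L))$ has a semiorthogonal decomposition whose components are derived categories of products of symmetric products of $X$ and copies of $\Jac(X)$.
\end{conjecture}

Many components of this form are constructed in \cite{LM23, Xu25}. One may hope that such a decomposition is canonical, so that every semiorthogonal component can be broken into these pieces. This would rule out phantoms, and the fullness of a proposed decomposition could be checked in the Grothendieck group. We show that this hope fails on every curve.

\begin{theoremletter}\label{thm:phantom}
There is an absolute constant $r_{0}$ such that for every curve $X$ of genus $g \ge 2$, every $r \ge r_{0}$, and every $L$ of degree prime to $r$, the category $\rD^{b}(\rM(r, L))$ contains a phantom and does not have the Jordan-H\"older property.
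\end{theoremletter}

Here the \emph{Jordan-H\"older property} means that every semiorthogonal decomposition refines to one with indecomposable components, and that any two such maximal decompositions have the same components up to order and equivalence.

\begin{remark}
\begin{enumerate}
\item We neither prove nor disprove Conjecture \ref{conj:GL}. Theorem \ref{thm:phantom} shows that some decompositions cannot be refined to the conjectured form. We do not compute $r_{0}$.
\item Phantoms were constructed by Gorchinskiy-Orlov (\cite{GO13}), and Krah found one on a rational surface (\cite{Kra24}). Our phantom is induced from Krah's. Fano varieties that inherit his phantom through the blow-up formula appear in \cite[Problem 21]{Rep26}. That mechanism is not available on $\rM(r, L)$, whose Picard number is one.
\end{enumerate}
\end{remark}

\subsection{Moduli spaces of smaller rank}

For coprime integers $s \ge 1$ and $e$, let $\rM(s, e)$ be the moduli space of stable bundles of rank $s$ and degree $e$, with varying determinant. These spaces also occur as components, ordered by slope.

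\begin{theoremletter}\label{thm:lowerrank}
Let $(s_{1}, e_{1}), \cdots, (s_{k}, e_{k})$ be coprime pairs whose slopes $\mu_{i} = e_{i}/s_{i}$ are strictly increasing. Suppose that
\[
	(r-1)(g-1) > s_{i}s_{j}(g-1+\mu_{j}-\mu_{i}) \quad \text{for all } i \le j.
\]
Then there is a semiorthogonal decomposition
\[
	\rD^{b}(\rM(r, L)) = \langle \cA, \rD^{b}(\rM(s_{1}, e_{1})), \cdots, \rD^{b}(\rM(s_{k}, e_{k})) \rangle.
\]
In particular, $\rD^{b}(\rM(s, e))$ is embedded into $\rD^{b}(\rM(r, L))$ whenever $r \ge s^{2}+2$.
\end{theoremletter}

\subsection{Sketch of proof}

Let $\bD_{n} := \rD^{b}_{S_{n}}(X^{n})$, and let $\bA$ be the bounded derived category of the quiver $\bullet \to \bullet$. The embedding of Theorem \ref{thm:universality} is a composition
\[
	\cT_{\CC} \otimes \rD^{b}(\Jac(X)^{2N}) \to \bA^{\otimes N} \otimes \rD^{b}(\Jac(X)^{2N}) \stackrel{\Psi}{\longrightarrow} \bD_{n} \stackrel{\Phi}{\longrightarrow} \rD^{b}(\rM(r, L)).
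\]
We discuss the three functors from right to left.

\subsubsection{Box powers of the Poincar\'e bundle}

The kernel of $\Phi$ is the $n$-th box power of the Poincar\'e bundle. In Section \ref{sec:symmetric}, we show that $\Phi$ is fully faithful on objects built from box powers of bundles of rank less than $r$, provided that $n \le (r-1)(g-1)$. The linearity of this bound in $g$ makes our results uniform in the genus. Closely related statements are proved in \cite{LM23, Xu25} by representation theory. We use instead the stack of injective maps from a fixed bundle, in the spirit of \cite{BGL94}. Theorem \ref{thm:lowerrank} follows by composing $\Phi$ with Krug's embedding of $\rD^{b}(\rM(s, e))$ into $\bD_{n}$ (\cite{Kru26}).

\subsubsection{Unstable strata}

In Section \ref{sec:unstable}, we extend Krug's construction from stable bundles to a very unstable stratum of the moduli stack. His criterion does not apply there, because the bundles have many automorphisms. These automorphisms provide a grading, and in rank two a suitable pair of graded pieces is glued along a determinant line bundle. This produces $\bA$, and a stratum of rank $2N$ produces $\bA^{\otimes N}$.

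\subsubsection{Posets}

In Section \ref{sec:posets}, we embed $\cT$ into the derived category of a finite poset, and hence into $\bA^{\otimes N}$. As in \cite{Orl16}, we add one exceptional object at a time. The gluing data are realized by simplicial complexes, using Serre's theorem on rational stable homotopy. The proofs are completed in Section \ref{sec:phantom}.

\subsection*{Conventions}
\begin{itemize}
\item The base field is $\CC$, except in Section \ref{sec:posets}, where it is $\QQ$.
\item All functors are derived. Categories are dg enhanced, and their tensor products are taken to be pretriangulated and idempotent complete. An embedding is a fully faithful dg functor. An embedding between smooth and proper categories is admissible.
\item A dg category with a semiorthogonal decomposition into two components is determined by these components and the Hom bimodule between them (\cite[Section 4]{KL15}).
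\item All stacks have affine stabilizers. On those of finite type we freely use base change and the projection and K\"unneth formulas (\cite{DG13}).
\item For families of sheaves on $X$, the symbols $\RHom$ and $\Ext$ denote the relative versions, which live on the base of the family.
\item The stack $\cM(r, L)$ is the fiber over $L$ of the determinant map from the stack of all rank $r$ bundles to the Picard scheme. Its stable locus $\cM(r, L)^{s}$ is a $\Gm$-gerbe over $\rM(r, L)$.
\end{itemize}

\section{Strata and weights}\label{sec:weights}

In this section, we recall the weight argument of Teleman and Halpern-Leistner (\cite{Tel00, HL15}) in the elementary form that we need.

Let $\gr : \cS \to \cZ$ be a morphism of stacks of finite type, and suppose that $\Gm$ acts by central automorphisms on the objects of $\cZ$. Then every quasi-coherent complex on $\cZ$ splits by weights, and only the weight zero part has cohomology. We say that a perfect complex on $\cS$ \emph{has weights $\ge w$} if it is a finite iterated extension of pull-backs of perfect complexes of weights $\ge w$.

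\begin{definition}\label{def:positive}
Let $\iota : \cS \to \cW$ be a closed immersion of smooth stacks of finite type, with normal bundle $\cN$. We call $\cS$, together with $\gr$, a \emph{positive stratum} if:
\begin{enumerate}
\item The cone of $\cO_{\cZ} \to \gr_{*}\cO_{\cS}$ has only positive weights;
\item $\cN$ is filtered by pull-backs of vector bundles of positive weights.
\end{enumerate}
The case $\cS = \cW$ is allowed.
\end{definition}

\begin{lemma}\label{lem:weights}
Let $\cS \subset \cW$ be a positive stratum.
\begin{enumerate}
\item We have $\RG(\cS, \cO) = \RG(\cZ, \cO)$. A perfect complex on $\cS$ of weights $\ge 1$ has no cohomology.
\item If $\cV$ is a perfect complex on $\cW$ and $\iota^{*}\cV \otimes \det \cN$ has weights $\ge 1$, then $\RG(\cW, \cV) \cong \RG(\cW \setminus \cS, \cV)$.
\item The functor $\iota_{*}\gr^{*}$ is fully faithful on perfect complexes of any one fixed weight.
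\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from the projection formula. The only nonzero local cohomology sheaf of $\cO_{\cW}$ along $\cS$ has an exhaustive increasing filtration with quotients $\det \cN \otimes \Sym^{k}\cN$. By (1), $\cV$ has no cohomology with support in $\cS$, and we obtain (2). Finally, the functor $\iota^{!}\iota_{*}$ has a finite filtration with quotients $- \otimes \wedge^{q}\cN[-q]$. Thus, the weight preserving part of $\gr_{*}\iota^{!}\iota_{*}\gr^{*}$ is the identity, which proves (3).
\end{proof}

\begin{example}\label{ex:filtration}
Let $\cU_{1}, \cdots, \cU_{k}$ be open substacks of finite type of the stack of coherent sheaves on $X$, each of fixed rank and degree. Suppose that $\Hom(E_{i}, E_{j}) = 0$ for $E_{i} \in \cU_{i}$, $E_{j} \in \cU_{j}$, and $i < j$. Let $\cS$ be the stack of sheaves with an increasing filtration whose successive quotients are $E_{i} \in \cU_{i}$, and let $\gr : \cS \to \cZ := \prod \cU_{i}$. This map is an iterated vector bundle stack, and $\gr_{*}\cO_{\cS}$ has a filtration with associated graded
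\[
	\Sym\Big(\bigoplus_{i < j}\RHom(E_{j}, E_{i})^{*}[-1]\Big).
\]
Forgetting the filtration is an unramified map, whose normal bundle is filtered by the bundles $\Ext^{1}(E_{i}, E_{j})$ for $i < j$. Let $\Gm$ act on $E_{i}$ with weight $i$. Then $\cS$ is a positive stratum in any open substack of finite type into which it is a closed immersion.

This applies to Harder-Narasimhan strata (\cite{Sha77}, \cite[Section 1]{TW09}). The determinant map is smooth on these strata, so the same description holds in $\cM(r, L)$.
\end{example}

\section{Box powers of the Poincar\'e bundle}\label{sec:symmetric}

For a family $\cF$ of vector bundles on $X$ over a base $Z$, let $\cF^{\boxtimes n}$ be its box power on $X^{n} \times Z$, with the permutation action of $S_{n}$. The K\"unneth formula gives
\begin{equation}\label{eqn:Kunneth}
	\RHom_{\bD_{n}}(F^{\boxtimes n}, F'^{\boxtimes n}) \cong \Sym^{n}\RHom(F, F'),
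\end{equation}
also in families.

\begin{definition}
Let $\bD_{n}^{s} \subset \bD_{n}$ be the left orthogonal of the class of all objects $C$ such that $\RHom(F^{\boxtimes n}, C) = 0$ for every rank $s$ vector bundle $F$. It is a thick subcategory.
\end{definition}

\begin{lemma}\label{lem:membership}
Let $\cF$ be a family of rank $s$ bundles over a smooth projective variety $Z$. The Fourier-Mukai transform $\rD^{b}(Z) \to \bD_{n}$ with kernel $\cF^{\boxtimes n}$ takes values in $\bD_{n}^{s}$.
\end{lemma}

\begin{proof}
Let $C$ be as in the definition. Up to a twist and a shift, the right adjoint sends $C$ to a perfect complex whose fibers are $\RHom(\cF_{z}^{\boxtimes n}, C) = 0$. Hence it sends $C$ to zero.
\end{proof}

Let $\cE$ be a Poincar\'e bundle on $X \times \rM(r, L)$, and let $p$ and $q$ be the projections from $X^{n} \times \rM(r, L)$. We set
\[
	\Phi : \bD_{n} \to \rD^{b}(\rM(r, L)), \qquad \Phi(G) = q_{*}(p^{*}G \otimes \cE^{\boxtimes n})^{S_{n}}.
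\]

\begin{theorem}\label{thm:Phi}
Suppose that $1 \le s < r$ and $1 \le n \le (r-1)(g-1)$. For all $G \in \bD_{n}^{s}$ and $G' \in \bD_{n}$, the map $\RHom(G, G') \to \RHom(\Phi G, \Phi G')$ is an isomorphism.
\end{theorem}

We first treat the case in which $G$ is a box power and $G'$ is a point. Write $\rM = \rM(r, L)$ and $\cM = \cM(r, L)$, and use $\cE$ also for the universal bundle over $\cM$. Fix a rank $s$ bundle $F$ and a point $\bp = (p_{1}, \cdots, p_{n}) \in X^{n}$. We set $F_{\bp} = \bigotimes F_{p_{i}}$, $\cE_{\bp} = \bigotimes \cE_{p_{i}}$, and
\[
	\cV_{F} := \Sym^{n}(\RHom(F, \cE))^{*} \otimes \cE_{\bp}.
\]
This is a perfect complex of amplitude $[-n, 0]$. Scalars act on it trivially, so its cohomology on $\cM^{s}$ and on $\rM$ is the same. Evaluation defines a map
\[
	u_{F} : F_{\bp} \to \RG(\cM, \cV_{F}), \qquad \textstyle\bigotimes v_{i} \mapsto \big(\varphi \mapsto \bigotimes \varphi(v_{i})\big).
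\]

\begin{lemma}\label{lem:quantization}
The restriction $\RG(\cM, \cV_{F}) \to \RG(\rM, \cV_{F})$ is an isomorphism.
\end{lemma}

\begin{proof}
Consider a Harder-Narasimhan stratum with $k \ge 2$ factors of ranks $r_{i}$ and slopes $\mu_{1} > \cdots > \mu_{k}$. We use the weights of Example \ref{ex:filtration}. The restriction of $\cV_{F}$ has weights $\ge -n(k-1)$. Put $t_{c} = r_{1} + \cdots + r_{c}$. The weight of $\det \cN$ is
\[
	\sum_{i < j}(j-i)r_{i}r_{j}(\mu_{i} - \mu_{j} + g-1) > (g-1)\sum_{c=1}^{k-1}t_{c}(r-t_{c}) \ge (g-1)(r-1)(k-1).
\]
Since $n \le (r-1)(g-1)$, Lemma \ref{lem:weights} (2) applies. So the assertion holds for every open union of finitely many strata. We conclude by taking the limit over these open substacks.
\end{proof}

Let $\cY_{F}$ be the stack of pairs $(E, \varphi)$, where $E \in \cM$ and $\varphi : F \to E$ is an injective map of sheaves. The formula for $u_{F}$ also defines a map $F_{\bp} \to \RG(\cY_{F}, \cE_{\bp})$.

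\begin{lemma}\label{lem:injections}
The stack $\cY_{F}$ is smooth, and $F_{\bp} \to \RG(\cY_{F}, \cE_{\bp})$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $\cC$ be the smooth stack of coherent sheaves $Q$ of rank $r-s > 0$ and determinant $L' = L \otimes \det F^{*}$. Then $\cY_{F}$ is open in the vector bundle stack over $\cC$ of extensions $0 \to F \to E \to Q \to 0$. Hence $\cY_{F} \to \cC$ is smooth.

We stratify $\cC$ by the length $\ell$ of the torsion subsheaf $T \subset Q$. Each stratum is smooth, with normal bundle $\Ext^{1}(T, Q')$, where $Q' = Q/T$. Let $\cY_{\ell} \subset \cY_{F}$ be its preimage. On $\cY_{\ell}$, the saturation $F'$ of $F$ fits into an exact sequence of vector bundles
\[
	0 \to F' \to E \to Q' \to 0.
\]
Thus, $\cY_{\ell}$ is the stack of such extensions over the stack $\cZ_{\ell}$ of pairs $(F \subset F', Q')$ with $\det F' \otimes \det Q' \cong L$. Let $\Gm$ act on $Q'$ with weight one and on $F'$ trivially. The push-forward of $\cO_{\cY_{\ell}}$ is $\Sym(\RHom(Q', F')^{*}[-1])$, whose generators have weight one. The normal bundle also has weight one, and $\cE_{\bp}$ has weights $\ge 0$.

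By Lemma \ref{lem:weights} (2), removing the strata with $\ell > 0$ does not change the cohomology of $\cE_{\bp}$. On $\cY_{0}$, the quotient $\cE_{\bp}/F_{\bp}$ has weights $\ge 1$. So Lemma \ref{lem:weights} (1) gives
\[
	\RG(\cY_{F}, \cE_{\bp}) \cong \RG(\cY_{0}, \cE_{\bp}) \cong F_{\bp} \otimes \RG(\cM(r-s, L'), \cO).
\]
To be precise, we apply the lemma over the open substacks of $\cC$ on which the slopes of all quotient bundles of $Q$ are bounded below by a constant, and pass to the limit. These are of finite type, and the condition depends only on $Q'$.

It remains to see that $\RG(\cM(r-s, L'), \cO) = \CC$. This is clear if $r - s = 1$. For $L' = \cO$, it follows from Teleman's theorem that the structure sheaf of the stack of $\mathrm{SL}_{r-s}$-bundles has cohomology $\CC$ (\cite{Tel98}), as that stack is a $\Gm$-torsor over $\cM(r-s, \cO)$. The general case follows because the Hecke correspondence is a projective bundle over both $\cM(r-s, L')$ and $\cM(r-s, L'(-x))$.
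\end{proof}

Fix $x \in X$ and set $F_{m} = F(-mx)$.

\begin{lemma}\label{lem:approximation}
For $m \gg 0$, the map $u_{F_{m}} : (F_{m})_{\bp} \to \RG(\rM, \cV_{F_{m}})$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $\mu = \deg L/r$. If $E \in \cM$ has Harder-Narasimhan factors of ranks $r_{i}$ and slopes $\mu_{i}$, we set $\delta(E) = \sum r_{i}\max\{\mu - \mu_{i}, 0\}$. The codimension of the stratum of $E$ is
\[
	\sum_{i < j}r_{i}r_{j}(\mu_{i} - \mu_{j} + g-1) \ge \sum_{\mu_{i} \ge \mu > \mu_{j}}r_{i}r_{j}(\mu_{i} - \mu_{j}) = r\delta(E).
\]
Put $c = n + \dim \rM + 1$. The substack $\cM^{\circ} := \{\delta \le c\}$ is open and of finite type, and its complement has codimension $> c$. Let $\cY^{\circ}$ be its preimage in $\cY := \cY_{F_{m}}$.

For $m \gg 0$, the bundle $F_{m}^{*}$ is filtered by line bundles of degree at least $2g-1-\mu$. A semistable bundle of rank $t$ and slope $\sigma$ has $h^{0} \le t\max\{\sigma + 1, 0\}$. By Serre duality, we obtain $h^{1}(F_{m}^{*} \otimes E) \le s\delta(E)$ for all $E \in \cM$. On the other hand, $\cY$ has dimension at least $\dim \cM + \chi(F_{m}^{*} \otimes E)$ at every point. Hence the preimage of the stratum of $E$ has codimension at least $(r-s)\delta(E)$ in $\cY$. In particular, $\cY \setminus \cY^{\circ}$ has codimension $> c$.

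After increasing $m$, we may assume that $\RHom(F_{m}, \cE)$ is a vector bundle on $\cM^{\circ}$, and that the evaluation at $c+1$ fixed distinct points of $X$ is surjective. Let $\cH$ be its total space. A non-injective map drops rank at each of these points, so $\cH \setminus \cY^{\circ}$ has codimension $> c$.

The bundle $\cE_{\bp}$ has scalar weight $n$, so only functions of degree $n$ on $\cH$ contribute to its cohomology. For $i < c-n$, we therefore have isomorphisms
\[
	\rH^{i}(\cM, \cV_{F_{m}}) \cong \rH^{i}(\cM^{\circ}, \cV_{F_{m}}) \cong \rH^{i}(\cH, \cE_{\bp}) \cong \rH^{i}(\cY^{\circ}, \cE_{\bp}) \cong \rH^{i}(\cY, \cE_{\bp}),
\]
compatible with the maps from $(F_{m})_{\bp}$. By Lemmas \ref{lem:quantization} and \ref{lem:injections}, $u_{F_{m}}$ is an isomorphism in degrees $i \le \dim \rM$. In higher degrees both sides vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Phi}]
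Let $\Phi^{L}$ and $\Phi^{R}$ be the adjoints of $\Phi$. Let $O_{\bp} \in \bD_{n}$ be the object induced from the skyscraper sheaf at $\bp$, and let $C_{\bp}$ be the cone of $O_{\bp} \to \Phi^{R}\Phi(O_{\bp})$. We have
\[
	\Phi((F^{*})^{\boxtimes n}) = \Sym^{n}\RHom(F, \cE), \quad \Phi(O_{\bp}) = \cE_{\bp}, \quad \RHom((F^{*})^{\boxtimes n}, O_{\bp}) = F_{\bp},
\]
and the map induced by $\Phi$ on the last space is $u_{F}$. So Lemma \ref{lem:approximation} says that $\RHom((F_{m}^{*})^{\boxtimes n}, C_{\bp}) = 0$ for $m \gg 0$.

The line bundle $\cO(x)^{\boxtimes n}$ descends to an ample line bundle $A$ on $X_{n}$. Let $H \in \rD^{b}(X_{n})$ be the invariant push-forward of $F^{\boxtimes n} \otimes C_{\bp}$. Then $\RG(X_{n}, H \otimes A^{-m}) = 0$ for $m \gg 0$, and hence $H = 0$. Thus, $\RHom((F^{*})^{\boxtimes n}, C_{\bp}) = 0$ for every rank $s$ bundle $F$.

Now let $G \in \bD_{n}^{s}$. By definition, $\RHom(G, C_{\bp}) = 0$. Equivalently, the cone of $\Phi^{L}\Phi G \to G$ is left orthogonal to $O_{\bp}$. Since $\bp$ is arbitrary, this cone is zero.
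\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lowerrank}]
Take $n = (r-1)(g-1)$. For $i = j$, the assumption says that $n \ge s_{i}^{2}(g-1) + 1 = \dim \rM(s_{i}, e_{i})$, or equivalently, $r \ge s_{i}^{2} + 2$. Krug proved that for $n \ge \dim \rM(s_{i}, e_{i})$, the $n$-th box power of a Poincar\'e bundle defines an embedding $\rD^{b}(\rM(s_{i}, e_{i})) \to \bD_{n}$ (\cite[Theorem 1.1]{Kru26}). Its image lies in $\bD_{n}^{s_{i}}$ by Lemma \ref{lem:membership}.

Let $i < j$, $F_{i} \in \rM(s_{i}, e_{i})$, and $F_{j} \in \rM(s_{j}, e_{j})$. Then $\Hom(F_{j}, F_{i}) = 0$, and $\Ext^{1}(F_{j}, F_{i})$ has dimension $s_{i}s_{j}(g-1+\mu_{j}-\mu_{i}) < n$. By \eqref{eqn:Kunneth},
\[
	\RHom(F_{j}^{\boxtimes n}, F_{i}^{\boxtimes n}) = \wedge^{n}\Ext^{1}(F_{j}, F_{i})[-n] = 0.
\]
Skyscraper sheaves form a spanning class, so the $k$ images are semiorthogonal. Now we apply Theorem \ref{thm:Phi}.
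\end{proof}

\section{Sheaves on an unstable stratum}\label{sec:unstable}

The goal of this section is the following statement.

\begin{theorem}\label{thm:cube}
Let $N \ge 1$, $s = 2N$, $B = (2g-1)(s^{3}-s)/3$, and $n = 7sB$. There is an embedding
\[
	\bA^{\otimes N} \otimes \rD^{b}(\Jac(X)^{2N}) \hookrightarrow \bD_{n}^{s}.
\]
\end{theorem}

\subsection{The stratum}

Set $d_{i} = -(2g-1)i$ for $1 \le i \le s$. Let $\cS$ be the Harder-Narasimhan stratum of rank $s$ bundles whose factors are line bundles $L_{i}$ of degrees $d_{i}$. We do not fix the determinant. Let $\cU$ be the open substack of bundles of the same rank and degree whose Harder-Narasimhan polygon lies on or below that of $\cS$. It is of finite type, and $\iota : \cS \to \cU$ is a closed immersion (\cite{Sha77}). We denote the universal bundle over $\cU$ by $\cF$.

Let $Z = \prod \Pic^{d_{i}}(X) \cong \Jac(X)^{s}$ and $T = \Gm^{s}$. After choosing Poincar\'e line bundles, we have the map $\gr : \cS \to \cZ := Z \times BT$ and its section $\sigma$ given by the direct sum. The $T$-weight of $L_{i}$ is the standard basis vector $\epsilon_{i} \in \ZZ^{s}$. Consider the two vector bundles on $\cZ$
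\[
	\fn = \bigoplus_{i < j}\Hom(L_{j}, L_{i}), \qquad \nu = \sigma^{*}\cN = \bigoplus_{i < j}\Ext^{1}(L_{i}, L_{j}).
\]
The $(i, j)$ summands of $\fn^{*}$ and $\nu$ have weight $\epsilon_{j} - \epsilon_{i}$. Their ranks are $d_{i} - d_{j} - (g-1)$ and $d_{i} - d_{j} + (g-1)$, respectively. In particular, $\rk (\fn^{*} \oplus \nu) = B$. Let $\Gamma \subset \ZZ^{s}$ be the set of weights of $\wedge^{\bullet}(\fn^{*} \oplus \nu)$. For $\gamma \in \Gamma$ and all $i$, we have
\begin{equation}\label{eqn:Gamma}
	|\gamma_{i}| \le B, \qquad -B \le \gamma_{1} + \cdots + \gamma_{i} \le 0.
\end{equation}

Since $\Ext^{1}(L_{j}, L_{i}) = 0$ for $i < j$, the stack $\cS$ is the classifying stack over $Z$ of the automorphism group of $\bigoplus L_{i}$. Thus, $\sigma$ is an affine space bundle with relative cotangent bundle $\fn^{*}$, and the relative de Rham complex is a finite $\cO_{\cS}$-linear resolution
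\begin{equation}\label{eqn:deRham}
	0 \to \cO_{\cS} \to \sigma_{*}\cO_{\cZ} \to \sigma_{*}\fn^{*} \to \sigma_{*}\wedge^{2}\fn^{*} \to \cdots.
\end{equation}

For $a \in \ZZ^{s}$, let $\chi_{a}$ be the character of $T$ of weight $a$, and define
\[
	I_{a} : \rD^{b}(Z) \to \rD^{b}(\cU), \qquad I_{a}(G) = \iota_{*}\gr^{*}(G \otimes \chi_{-a}).
\]
Put $a^{0} = (7B, \cdots, 7B)$. Let $\cB \subset \rD^{b}(\cU)$ be the thick subcategory generated by the images of $I_{a}$ for $a \in a^{0} + \Gamma$. Note that the coordinates of such a weight $a$ add up to $n$.

\begin{proposition}\label{prop:cube}
There is an embedding $\bA^{\otimes N} \otimes \rD^{b}(Z) \hookrightarrow \cB$.
\end{proposition}

\begin{proof}
\textsf{Step 1.} Rank two.

For $1 \le k \le N$, we apply the above construction to the two degrees $(d_{2k-1}, d_{2k})$. We obtain $\cS_{k} \subset \cU_{k}$, $Z_{k}$, $\fn_{k}$, $\nu_{k}$, and functors $I^{k}_{a}$ for $a \in \ZZ^{2}$. The bundle $\fn_{k}^{*} \oplus \nu_{k}$ has rank $m := 2(2g-1)$ and the single weight $\alpha := (-1, 1)$.

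By Example \ref{ex:filtration} and the proof of Lemma \ref{lem:weights} (3), the functor $\gr_{*}\iota^{!}\iota_{*}\gr^{*}$ has a finite filtration with quotients
\[
	- \otimes \wedge^{p}\fn_{k}^{*} \otimes \wedge^{q}\nu_{k}[-p-q].
\]
The only term of weight zero is the identity. The only term of weight $m\alpha$ is $- \otimes D[-m]$, where $D = \det(\fn_{k}^{*} \oplus \nu_{k})$. There is no term of weight $-m\alpha$. Hence for $a = (7B, 7B)$ and $b = a + m\alpha$, both $I^{k}_{a}$ and $I^{k}_{b}$ are fully faithful, and we have isomorphisms of bimodules
\[
	\RHom(I^{k}_{b}G', I^{k}_{a}G) = 0, \qquad \RHom(I^{k}_{a}G, I^{k}_{b}G') \cong \RHom_{Z_{k}}(G, G' \otimes D[-m]).
\]
Thus, the category $\cB_{k}$ generated by the two images is a gluing of two copies of $\rD^{b}(Z_{k})$ along an autoequivalence. Therefore $\cB_{k} \cong \bA \otimes \rD^{b}(Z_{k})$. All of its objects have the same scalar weight $-14B$.

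\textsf{Step 2.} Products.

Let $\cS'$ be the stack of filtered bundles with successive quotients in $\cU_{1}, \cdots, \cU_{N}$. The slopes of a bundle in $\cU_{k}$ lie in $[d_{2k}, d_{2k-1}]$. So the assumption of Example \ref{ex:filtration} holds, and there is an unramified map $\iota' : \cS' \to \cU$.

For $E \in \cU$, a subsheaf of rank $2k$ and degree $d_{1} + \cdots + d_{2k}$ reaches a vertex of the bounding polygon, so it belongs to the Harder-Narasimhan filtration of $E$. Hence $\cS'$ is the relative Quot scheme of all flags of subsheaves with these ranks and degrees, and $\iota'$ is proper and injective. It follows that $\iota'$ is a closed immersion, and $\cS'$ is a positive stratum with $\gr' : \cS' \to \prod \cU_{k}$.

By the K\"unneth formula, $\bigotimes \cB_{k} \cong \bA^{\otimes N} \otimes \rD^{b}(Z)$ is embedded into the perfect complexes of a single weight on $\prod \cU_{k}$. By Lemma \ref{lem:weights} (3), $\iota'_{*}{\gr'}^{*}$ embeds it into $\rD^{b}(\cU)$. The preimage of $\prod \cS_{k}$ in $\cS'$ is $\cS$. So by base change, the image is generated by the images of $I_{a}$ for
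\[
	a = a^{0} + m\sum_{k \in J}(\epsilon_{2k} - \epsilon_{2k-1}), \qquad J \subset \{1, \cdots, N\}.
\]
These weights lie in $a^{0} + \Gamma$.
\end{proof}

\subsection{Box powers of unstable bundles}

Let $p : X^{n} \times \cU \to X^{n}$ be the projection. For $P \in \cB$, we define
\[
	\Psi(P) = p_{*}(P \otimes \cF^{\boxtimes n}).
\]
By \eqref{eqn:deRham}, $\Psi(I_{a}G)$ is a finite iterated extension of direct summands of transforms of objects of $\rD^{b}(Z)$ with the kernel $(\bigoplus L_{i})^{\boxtimes n}$. Thus, $\Psi$ takes values in $\bD_{n}^{s}$ by Lemma \ref{lem:membership}. Theorem \ref{thm:cube} follows from Proposition \ref{prop:cube} and the next result.

\begin{proposition}\label{prop:Psi}
The functor $\Psi : \cB \to \bD_{n}^{s}$ is fully faithful.
\end{proposition}

We compare the convolution of the kernel and its adjoint with the diagonal of $\cU$. The description of the diagonal by the relative Hom complex goes back to \cite{Bea95} in the stable case. On $\cU \times \cU$, with universal bundles $\cF_{1}$ and $\cF_{2}$, we set
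\[
	\cR = \Sym(\RHom(\cF_{1}, \cF_{2})^{*}), \qquad \cK = \Sym^{n}(\RHom(\cF_{1}, \cF_{2})^{*}) \subset \cR.
\]
Evaluation at the identity gives a map $\cR \to \Delta_{*}\cO_{\cU}$. Let $\rho : \cK \to \Delta_{*}\cO_{\cU}$ be its restriction.

\begin{lemma}\label{lem:diagonal}
Let $c, c' \in a^{0} + \Gamma - \Gamma$. The pull-back of $\rho$ to $\cZ \times \cZ$ is an isomorphism in the $T \times T$-weight $(c, -c')$.
\end{lemma}

\begin{proof}
Locally on $\cU \times \cU$, we represent $\RHom(\cF_{1}, \cF_{2})$ by a complex of vector bundles $V^{0} \to V^{1}$. Then $\cR$ is the Koszul complex, on the total space of $V^{0}$, of the section of $V^{1}$ that cuts out the homomorphisms $\cF_{1} \to \cF_{2}$. The isomorphisms form an open part of this zero locus, which is the diagonal $\cU$. Its codimension is $\rk V^{0} + \dim \cU = \rk V^{1}$, so the Koszul complex is a resolution there. Thus, $\Delta_{*}\cO_{\cU}$ is obtained from $\cR$ by removing the closed set of non-invertible homomorphisms. This description commutes with base change.

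Over $\cZ \times \cZ$, the Hom complex is $\bigoplus_{i, j}\RHom(L_{i}, L_{j}')$. For $i > j$, the summand is a vector bundle in degree zero. For $i < j$, it is a vector bundle in degree one, and the total rank of these bundles is at most $B$. For $i = j$, it is locally on $Z \times Z$ of the form $\cO \to \cO^{g}$, so it contributes one even generator $t_{i}$ and $g$ odd generators to $\cR$. Every homomorphism is triangular, and it is invertible if and only if all $t_{i}$ are nonzero. Therefore the pull-back of $\cR \to \Delta_{*}\cO_{\cU}$ is locally
\[
	\cR \hookrightarrow \cR[t_{1}^{-1}, \cdots, t_{s}^{-1}].
\]
As $\sum c_{i} = n$, the weight $(c, -c')$ part of $\cR$ is contained in $\cK$. It suffices to show that no monomial of this weight contains a negative power of some $t_{i}$.

Take such a monomial, and let $m_{ij}$ be its degree in the generators coming from $\RHom(L_{i}, L_{j}')$. The matrix $(m_{ij})$ has row sums $c$ and column sums $c'$, and its off-diagonal entries are nonnegative. The generators with $i < j$ are odd, so $\sum_{i < j}m_{ij} \le B$. For each $k$, \eqref{eqn:Gamma} gives
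\[
	\sum_{j \le k < i}m_{ij} = \sum_{i \le k < j}m_{ij} + \sum_{i \le k}(c_{i}' - c_{i}) \le B + 2B.
\]
Hence the off-diagonal entries of any row add up to at most $4B$. Since $c_{i} \ge 5B$ by \eqref{eqn:Gamma}, we obtain $m_{ii} \ge B > g$. The odd generators contribute at most $g$ to $m_{ii}$, so the exponent of $t_{i}$ is positive.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Psi}]
For a complex $\cC$ on $\cU \times \cU$, we write $\cC * P = \mathrm{pr}_{2*}(\mathrm{pr}_{1}^{*}P \otimes \cC)$. Let $\mathsf{S}$ be the Serre functor of $\bD_{n}$. Applying Serre duality twice and then \eqref{eqn:Kunneth}, we have isomorphisms on $\cU$
\[
\begin{split}
	\RHom_{\bD_{n}}(\Psi P, \cF^{\boxtimes n})^{*} &\cong \RHom_{\bD_{n}}(\cF^{\boxtimes n}, \mathsf{S}\Psi P)\\
	&\cong \RHom_{\bD_{n}}(\cF_{2}^{\boxtimes n}, \mathsf{S}\cF_{1}^{\boxtimes n}) * P \cong \cK * P.
\end{split}
\]
Hence $\RHom(\Psi P, \Psi P') \cong \RHom_{\cU}(\cK * P, P')$, naturally in $P'$. Since $(\Delta_{*}\cO_{\cU}) * P = P$, the map $\rho$ induces
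\[
	\theta : \RHom(P, P') \to \RHom(\Psi P, \Psi P').
\]

We claim that $\theta$ is an isomorphism for $P = I_{a}G$ and $P' = I_{b}G'$ with $a, b \in a^{0} + \Gamma$. Let $\cC$ be the cone of $\rho$. We need to show that
\[
	\RHom_{\cU}(\cC * P, P') = \RHom_{\cS}(\iota^{*}(\cC * P), \gr^{*}(G' \otimes \chi_{-b}))
\]
is zero. By \eqref{eqn:deRham}, it is enough that $\sigma^{*}\iota^{*}(\cC * P)$ has no component of weight $-c'$ for $c' \in b - \Gamma$. Applying \eqref{eqn:deRham} to the first factor, we see that this component is built from the components of $\cC|_{\cZ \times \cZ}$ of weights $(c, -c')$ with $c \in a - \Gamma$. They vanish by Lemma \ref{lem:diagonal}, and the claim follows.

By the naturality in $P'$, we have $\theta(f) = \Psi(f) \circ \theta(\mathrm{id}_{P})$. So in each degree, $\Psi : \Ext^{i}(P, P') \to \Ext^{i}(\Psi P, \Psi P')$ is an injective map between spaces of the same finite dimension. Thus, $\Psi$ is fully faithful on the generators of $\cB$, and hence on $\cB$.
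\end{proof}

\section{Exceptional collections and posets}\label{sec:posets}

In this section, we work over $\QQ$. For a finite poset $P$, let $\rD(P)$ be the bounded derived category of functors from $P$ to finite dimensional vector spaces. The indecomposable projective $\Pi_{p}$ has the value $\QQ$ at every $q \ge p$ and is zero elsewhere, and $\RHom(\Pi_{p}, V) = V(p)$.

\begin{proposition}\label{prop:poset}
Let $\cT$ be a proper dg category over $\QQ$ with a full exceptional collection. Then $\cT$ is embedded into $\rD(P)$ for a finite poset $P$, and into $\bA^{\otimes N}$ for $N = |P|$.
\end{proposition}

Let $P^{+}$ be $P$ with a new smallest element $0$. By a \emph{labeled complex}, we mean a finite simplicial complex $Y$ with an order preserving map $\lambda$ from its poset of nonempty simplices to $P^{+}$. Let $Y_{q}$ be the subcomplex of simplices with labels $\le q$. We always require that $Y_{0}$ is contractible. The relative chains $q \mapsto C_{*}(Y_{q}, Y_{0}; \QQ)$ define an object $C(Y) \in \rD(P)$.

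\begin{lemma}\label{lem:realization}
For every $R \in \rD(P)$, there are a labeled complex $Y$ and an integer $k$ such that $C(Y) \cong R[k]$.
\end{lemma}

\begin{proof}
Since $R$ is a bounded complex of projectives, it is obtained from zero by successively taking cones of maps $\Pi_{p}[j] \to R'$. The zero object is realized by a point. Suppose that $C(Y) \cong R'[k]$. Then such a map is a class $h \in \widetilde{\rH}_{j+k}(Y_{p}; \QQ)$. Multiplying $h$ by a nonzero integer does not change the cone.

We may replace $Y$ by its suspension, where the two new vertices have label $0$ and a cone over a simplex has the label of that simplex. This increases $k$ by one. By Serre's theorem (\cite{Ser53}), the stable Hurewicz map is a rational isomorphism. So after sufficiently many suspensions, a nonzero multiple of $h$ is represented by a map from a sphere to $Y_{p}$. We make this map simplicial by subdividing the sphere, and attach its simplicial mapping cone to $Y$. Giving the label $p$ to all new simplices, we obtain a labeled complex that realizes a shift of the cone.
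\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poset}]
We use induction on the length of the collection. Write $\cT = \langle E, \cT' \rangle$ with $E$ exceptional, and assume that $\cT' \subset \rD(P)$. The functor $\RHom(E, -)$ on $\cT'$ is of the form $\RHom(R, -)$ for some $R \in \cT'$. Choose $Y$ and $k$ as in Lemma \ref{lem:realization}, and let $K$ be the poset of simplices of $Y$.

Define a poset $P' = K \sqcup P^{+} \sqcup \{w\}$ by adding the following relations to those of $K$ and $P^{+}$:
\[
	\tau < w \;\text{ for all } \tau \in K, \qquad \tau < q \;\text{ for } \tau \in K,\ q \in P^{+} \text{ with } \lambda(\tau) \le q.
\]
Extension by zero from $P$ to $P'$ preserves projectives, so it is an embedding $\rD(P) \subset \rD(P')$. Let $E'$ be the indecomposable injective at $w$. It has the value $\QQ$ on $K \sqcup \{w\}$ and is zero elsewhere. It is exceptional, and $\RHom(V, E') = V(w)^{*} = 0$ for $V \in \rD(P)$.

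We compute the morphisms in the other direction. Let $C$ be the complex with terms $\bigoplus_{\dim \tau = j}\Pi_{\tau}$ and the simplicial boundary map. Its value at $\tau \in K$ is the chain complex of a closed simplex. Its values at $q \in P^{+}$ and at $w$ are $C_{*}(Y_{q})$ and $C_{*}(Y)$. Let $C' \subset C$ be the subcomplex supported on $P^{+} \sqcup \{w\}$. Then the augmentation gives a quasi-isomorphism $C/C' \cong E'/\Pi_{w}$, and there is an exact sequence
\[
	0 \to \big(C_{*}(Y_{0}) \otimes \Pi_{0}\big) \oplus \big(C_{*}(Y) \otimes \Pi_{w}\big) \to C' \to C(Y) \to 0.
\]
The objects $C$, $\Pi_{0}$, and $\Pi_{w}$ have no morphisms to $\rD(P)$. Hence, as dg functors of $V \in \rD(P)$,
\[
	\RHom(E', V) \cong \RHom(C/C', V) \cong \RHom(C'[1], V) \cong \RHom(R[k+1], V).
\]
So $\langle E'[-k-1], \cT' \rangle \subset \rD(P')$ has the same gluing bimodule as $\cT$, and it is equivalent to $\cT$.

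Finally, $p \mapsto \{q \mid q \le p\}$ identifies any finite poset $P$ with a full subposet of the Boolean lattice $\{0 < 1\}^{N}$, where $N = |P|$. Sending each $\Pi_{p}$ to the corresponding projective, we obtain an embedding of $\rD(P)$ into $\rD(\{0 < 1\}^{N}) = \bA^{\otimes N}$.
\end{proof}

\section{Phantoms on $\rM(r, L)$}\label{sec:phantom}

We now combine the results of the previous three sections.

\begin{proof}[Proof of Theorem \ref{thm:universality}]
By Proposition \ref{prop:poset}, $\cT_{\CC}$ is embedded into $\bA^{\otimes N}$ for some $N \ge 1$ that depends only on $\cT$. By Theorem \ref{thm:cube}, $\cT_{\CC} \otimes \rD^{b}(\Jac(X)^{2N})$ is embedded into $\bD_{n}^{s}$, where $s = 2N$ and
\[
	n = \frac{7(2g-1)(s^{4}-s^{2})}{3} \le 7s^{4}(g-1) = 112N^{4}(g-1).
\]
Here we used $2g-1 \le 3(g-1)$. If $r > 112N^{4}$, then $s < r$ and $n \le (r-1)(g-1)$. So $\Phi$ is fully faithful on $\bD_{n}^{s}$ by Theorem \ref{thm:Phi}. The source of the composition is smooth and proper, so its image is admissible.
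\end{proof}

Let $W$ be the blow-up of $\PP^{2}$ at ten points. It has a full exceptional collection of length $13$. We use the following result of Krah.

\begin{theorem}[\protect{\cite[Theorem 1.1 and Section 5]{Kra24}}]\label{thm:Krah}
If the ten points are in general position, then $\rD^{b}(W) = \langle \cP, E_{1}, \cdots, E_{13} \rangle$, where the $E_{i}$ are line bundles and $\cP$ is a universal phantom. That is, $\cP \otimes \rD^{b}(V)$ is a phantom for every smooth projective variety $V$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:phantom}]
The generality used in the proof of Theorem \ref{thm:Krah} is the vanishing of the global sections of finitely many line bundles. This is a nonempty Zariski open condition on $(\PP^{2})^{10}$, so we may choose the ten points to be rational. Then $W$ and its standard full exceptional collection are defined over $\QQ$. We apply Theorem \ref{thm:universality} to $\cT = \rD^{b}(W_{\QQ})$, and set $r_{0} = 112N^{4} + 1$ and $J = \Jac(X)^{2N}$.

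For $r \ge r_{0}$, we have $\rD^{b}(\rM(r, L)) = \langle \cA, \rD^{b}(W \times J) \rangle$ for some $\cA$. The two decompositions of $\rD^{b}(W)$ give
\[
\begin{split}
	\rD^{b}(\rM(r, L)) &= \langle \cA, \rD^{b}(J), \cdots, \rD^{b}(J) \rangle\\
	&= \langle \cA, \cP \otimes \rD^{b}(J), \rD^{b}(J), \cdots, \rD^{b}(J) \rangle,
\end{split}
\]
with $13$ copies of $\rD^{b}(J)$ in each line. The additional component $\cP \otimes \rD^{b}(J)$ is a phantom.

Suppose that the Jordan-H\"older property holds. Then each of $\cA$, $\rD^{b}(J)$, and $\cP \otimes \rD^{b}(J)$ has a decomposition into finitely many indecomposable components. Inserting these into the two lines, we obtain two maximal decompositions of different lengths. This is a contradiction.
\end{proof}

Our construction needs a large rank, and it leaves the small cases open.

\begin{question}
What is the smallest $r$ for which $\rM(r, L)$ carries a phantom? Does the Jordan-H\"older property hold for $r = 2$?
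\end{question}

The Jacobians in Theorem \ref{thm:universality} record the moduli of the line bundles $L_{i}$ on the stratum $\cS$, and our method does not remove them.

\begin{question}
In Theorem \ref{thm:universality}, is $\cT_{\CC}$ itself embedded into $\rD^{b}(\rM(r, L))$ for large $r$?
\end{question}

\end{document}
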